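\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate,a4wide}
\newtheorem*{definition}{Definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\dG}{{\rm d}\Gamma}
\newcommand{\dist}{{\rm dist}}
\newcommand{\br}[1]{\langle #1\rangle}

\title{Uniform Photon Number Bounds\\ for Non-Relativistic Quantum Electrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider an atom or a molecule minimally coupled to the quantized electromagnetic field, with a smooth ultraviolet cutoff and no infrared cutoff. We prove that, below the ionization threshold, the expected number of photons stays bounded uniformly in time. This settles a conjecture of Faupin and Sigal and replaces the known bound $O(t^{2/5})$. The charge is arbitrary and no Fermi golden rule is assumed. The bound persists when photons are weighted by $|k|^{-\nu}$ with $\nu<1$. The proof treats the bound states as the target subspace of an open system and turns their attractivity into a quantitative relaxation estimate.
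\end{abstract}

\section{Introduction}

\textbf{General context:} Conservation of energy limits the energy that a bound atom can radiate. Since photons are massless, it does not limit their number. Excluding an endless production of softer and softer photons is a basic form of the infrared problem.

With a photon mass or an infrared cutoff, the energy controls the number of emitted photons. The scattering theory of \cite{DG,FGS} rests on this fact. Without such a regularization, the long time dynamics has been controlled for the harmonic oscillator in the dipole approximation and its small perturbations \cite{Ar,Sp}. De Roeck and Kupiainen \cite{DK} obtained a time independent photon bound for the weakly coupled spin--boson model, which led to asymptotic completeness for that model \cite{DGK}.

For the standard model of non-relativistic quantum electrodynamics, the best estimate we know of lets the photon number $N$ grow like $t^{2/5}$. It is due to Bony, Faupin and Sigal \cite{BFS} and extends a bound of G\'erard \cite{Ge}. Faupin and Sigal isolated the estimate
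\begin{equation}\label{eq:FS}
\sup_{t\geq0}\|N^{1/2}\psi_t\|\leq C\big(\|N^{1/2}\psi_0\|+\|\psi_0\|\big)
\end{equation}
as the unproved hypothesis of their theory of Rayleigh scattering \cite{FS2}. They conjectured that it holds for a dense set of states \cite{FS1}. A weaker hypothesis of the same kind is used in \cite{GK}. In this paper we prove \eqref{eq:FS} on every spectral subspace strictly below the ionization threshold.

The strategy comes from the stability theory of open systems. Benoist, Pellegrini and Ticozzi \cite{BPT} consider a finite dimensional system with an invariant subspace. The weight outside that subspace is a linear Lyapunov function, carried by a block of the state which evolves on its own. If the subspace is attractive, this block has no stationary part, so it is strictly contracted and decays exponentially. We apply this reasoning with the bound states as target. Finite dimension is replaced by local compactness. The block is no longer exactly autonomous, but the error decays as a power of the distance to the surrounding photons.

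\bigskip
\noindent\textbf{Dynamics of interest:} Let $\cH_{\rm el}=\bigwedge^{n_e}L^2(\R^3;\mathbb C^2)$, with coordinates $X=(x_1,\dots,x_{n_e})\in\R^m$, $m=3n_e$. In polar coordinates $k=\omega\hat k$, the one-photon space is $\fh_+=L^2(\R_+,d\omega;\fg)$, where $\fg=L^2(S^2\times\{1,2\})$. We write $\cF(\cdot)$ for the bosonic Fock space, $\Omega$ for its vacuum, and $\phi(h)=a(h)+a^*(h)$. The Hamiltonian on $\cH_{\rm el}\otimes\cF(\fh_+)$ is
\[
H_C=\sum_{l=1}^{n_e}\Big[(p_l+\phi(g_{x_l}))^2+\gamma\,\sigma_l\cdot\phi({\rm curl}\,g_{x_l})\Big]+V+\dG(\omega),
\qquad g_x=e\,\kappa(\omega)\,\omega^{1/2}\,\varepsilon\,e^{-i\omega\hat k\cdot x}.
\]
Here $e,\gamma\in\R$ are arbitrary, $\kappa\in C_c^\infty([0,\infty))$ is real, and $\varepsilon$ denotes the real polarization vectors, which do not depend on $\omega$. The potential $V$ is real, permutation symmetric and infinitesimally $\Delta$-bounded. Coulomb potentials are included.

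We use two published results. First, $H_C$ is self-adjoint on $D(-\Delta+\dG(\omega))$ and bounded below \cite{Hi,HH}. Second, define the ionization threshold
\[
\Sigma=\lim_{R\to\infty}\inf\{\br{\psi,H_C\psi}\ |\ \psi\in D(H_C),\ \|\psi\|=1,\ \psi=0\text{ for }|X|<R\}.
\]
Then $e^{\beta|X|}\one(H_C\leq E)$ is bounded whenever $E+\beta^2<\Sigma$ \cite{Gr}.

The proofs take place in a more convenient representation. We first apply the Pauli--Fierz transformation $\cU=e^{i\phi(d\cdot g_0)}$, $d=\sum_lx_l$, a standard way to improve the infrared behaviour of the coupling (see \cite{GLL,FS2}). Following \cite{JP,Ge}, we then add uncoupled photons of negative frequency. Put
\[
\fh=L^2(\R,d\omega;\fg),\qquad \cH=\cH_{\rm el}\otimes\cF(\fh),\qquad H_f=\dG(|\omega|),
\]
\[
H=\cU H_C\cU^*+\dG(|\omega|\one_{\omega<0}),\qquad G=\cU H_C\cU^*+\dG(\omega\one_{\omega<0}),\qquad U_t=e^{-itG}.
\]
The operators $H$ and $G$ commute. Both equal $\cU H_C\cU^*$ on the physical vectors, those with no photon of negative frequency. We use $H$ for energy cutoffs and $G$ for the evolution.

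The Fourier transform $h(r)=(2\pi)^{-1/2}\int e^{i\omega r}h(\omega)d\omega$ turns the free evolution $h_t=e^{-it\omega}h$ into the translation $h(r-t)$. Photons thus come in from $r<0$, meet the atom near $r=0$, and leave towards $r>0$. Intervals always refer to the variable $r$.

\begin{definition}
For $I\subset\R$, let $N_I=\dG(\one_I)$ and let $Q_I$ be the orthogonal projector on $\ker N_I$. A vector $\Psi$ is said dark on $I$ if $Q_I\Psi=\Psi$.
\end{definition}

\noindent\textbf{Main results:} The first theorem concerns the original Hamiltonian. Its case $\nu=0$, $\mu=1$ is \eqref{eq:FS}.

\begin{thm}[Uniform photon number bound]\label{thm:number}
Let $E<\Sigma$ and $0\leq\nu<1$. There exists $C$ such that, for every measurable weight $0\leq\mu(\omega)\leq\omega^{-\nu}$ and every $\psi\in{\rm Ran}\,\one(H_C\leq E)\cap D(N^{1/2})$,
\[
\sup_{t\geq0}\|\dG(\mu)^{1/2}e^{-itH_C}\psi\|\leq\|\dG(\mu)^{1/2}\psi\|+C\|(N+1)^{1/2}\psi\|.
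\]
\end{thm}

The reason behind it is a relaxation property: an atom which is left in the dark stops radiating, whatever happened to it before.

\begin{thm}[Relaxation in the dark]\label{thm:dark}
Let $f\in C_c^\infty((-\infty,\Sigma))$. There exists $C$ such that, whenever $L\geq2$ and $[x-5L,x+5L]\subset[-t,0]$,
\[
\big\|(1-Q_{[x+t-2L,\,x+t+2L]})\,U_tf(H)\,Q_{[x-4L,\,x+4L]}\big\|\leq CL^{-1/2}(\ln L)^8.
\]
\end{thm}

The next corollary contains the conjecture of \cite{FS1}, and shows that photons do not accumulate at zero frequency.

\begin{cor}\label{cor:soft}
For $\psi$ in a dense subspace of ${\rm Ran}\,\one(H_C<\Sigma)$ and $\psi_t=e^{-itH_C}\psi$,
\[
\sup_{t\geq0}\br{\psi_t,N\psi_t}<\infty\qquad\text{and}\qquad\lim_{\epsilon\to0}\ \sup_{t\geq0}\br{\psi_t,\dG(\one_{\omega\leq\epsilon})\psi_t}=0.
\]
\end{cor}

Section 2 collects estimates on photons that stay away from the atom. In Section 3 we show that bound states surrounded by distant photons are almost invariant, and that they attract a fixed fraction of any state left in the dark. Section 4 iterates this contraction and proves the results above. Section 5 discusses their scope.

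\section{Kinematic Results--Propagation of Photons}

Fix $E_0<E_1<E_2<\Sigma$, with $E_0$ above $E$ and above the support of $f$. Put
\[
P=\one(H\leq E_2),\qquad\cK={\rm Ran}\,P,\qquad\cK_0=\cK\cap D(N^{1/2}),\qquad w_t=U_tw.
\]
The space $\cK$ is invariant under $G$, which is bounded on it. All cutoff functions are taken to vanish below $\inf\sigma(H)-1$. The symbol $\lesssim$ hides constants that depend only on the model, on these energies and on fixed cutoff functions. Finally $\br{y}=(1+|y|^2)^{1/2}$.

For $w\in D(H_f^{1/2})$, let $aw$ be the $\cH\otimes\fg$-valued function of $\omega$ such that $a(h)w=\br{h,aw}$. For a one-photon operator $T$ we have $\|Taw\|^2=\br{w,\dG(T^*T)w}$. In particular $\|\one_Iaw\|=\|N_I^{1/2}w\|$ for $w\in\cK_0$. Recall also that
\begin{equation}\label{eq:energy}
\|\phi(h)w\|\leq2\||\omega|^{-1/2}h\|\,\|H_f^{1/2}w\|+\|h\|\,\|w\|.
\end{equation}
For open $O\subset\R$, let $\cS(O)$ be the set of $h\in C_c^\infty(O;\fg)$ with $\int h(r)dr=0$. It is dense in $L^2(O;\fg)$ if $O$ contains a half line. The space $\cS(\R)$ is dense for the norm $\|(1+|\omega|^{-1/2})h\|$.

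Let $\cD$ be the space of vectors $w$ with $\br X^nw\in D(-\Delta+H_f)$ for all $n$. The next lemma contains all we need to know about the model.

\begin{lem}\label{lem:model}
For every $n$, the operator $(-\Delta+H_f+1)\br X^nP$ is bounded. On $\cD$,
\begin{equation}\label{eq:H}
H=\sum_{j\leq m}\pi_j^2+\sum_{j>m}S_j\phi(v_j)+V+c_0|d|^2+H_f,\qquad\pi_j=-i\partial_j+\phi(v_j),
\end{equation}
and $G$ is given by the same formula with $\dG(\omega)$ in place of $H_f$. The sums are finite, the $S_j$ are Hermitian spin matrices, and $\sum_{j\leq m}\partial_jv_j=0$. Each $v_j(X)$ equals $\omega^{3/2}\one_{\omega>0}$ times a smooth $\fg$-valued function of $(X,\omega)$, supported in ${\rm supp}\,\kappa$, whose derivatives are polynomially bounded in $X$.
\end{lem}

\begin{proof}
Let $w\in{\rm Ran}\,\one(H_C\leq E_2)$, let $F$ be a bounded regularization of $\br X^n$, and let $\pi^C_j$ be the kinetic momenta of $H_C$. Then
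\[
H_CFw=FH_Cw-2i\sum_j\pi_j^C(\partial_jF)w+(\Delta F)w.
\]
By the two quoted results and induction on $n$, the norm of $(-\Delta+H_f+1)\br X^nw$ is at most $C_n\|w\|$.

Conjugation by $\cU$ replaces $p_l$ by $p_l-\phi(g_0)$ and $\dG(\omega)$ by $\dG(\omega)-\phi(i\omega\,d\cdot g_0)+c_0|d|^2$. It leaves the vector potential and the magnetic field unchanged. Hence $\cU^{\pm1}$ act continuously on $\cD$, and \eqref{eq:H} holds. The $v_j$ are the components of $g_{x_l}-g_0$ for $j\leq m$. The others are the components of $\gamma\,{\rm curl}\,g_{x_l}$ and the function $-i\omega\,d\cdot g_0$. They have the stated form. Finally, the energy of the added photons is bounded on $\cK$.
\end{proof}

It follows that $\br X^n(H_f+1)^{1/2}\pi_jP$ is bounded for every $n$, and that for some $q$,
\begin{equation}\label{eq:v}
\|v_j(X;r)\|_\fg\lesssim\br X^q\br r^{-5/2},\qquad\int v_j(X;r)\,dr=0.
\end{equation}
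The source of the radiation is the operator $J=2\sum_{j\leq m}v_j\pi_j+\sum_{j>m}S_jv_j$, from $\cD$ to $\cH\otimes\fh$. Since $\sum_jv_j\pi_j=\sum_j\pi_jv_j$, we have
\begin{equation}\label{eq:J}
\|J(r)P\|+\|PJ(r)\|\lesssim\br r^{-5/2},\qquad\|J(\omega)P\|\lesssim\omega^{3/2}\one_{\omega>0}.
\end{equation}

Let $W(h)=\exp(a^*(h)-a(h))$ and $c_j(h)=2{\rm Re}\br{v_j(X),h}$.

\begin{lem}\label{lem:heis}
Let $w\in\cK$ and $(|\omega|^{-1/2}+|\omega|)h\in\fh$. Then, with $c_j=c_j(h_t)$,
\begin{align}
\frac d{dt}U_{-t}W(h_t)w_t&=iU_{-t}W(h_t)\Big[\sum_{j\leq m}(2c_j\pi_j+c_j^2)+\sum_{j>m}S_jc_j\Big]w_t,\label{eq:weyl}\\
U_{-t}a(h_t)w_t&=a(h)w-i\int_0^tU_{-s}\br{h_s,J}w_s\,ds,\label{eq:ann}\\
U_{-t}a^*(h_t)w_t&=a^*(h)w+i\int_0^tU_{-s}\br{h_s,J}^*w_s\,ds.\label{eq:cre}
\end{align}
The same identities hold with $(G,\omega)$ replaced by $(H,|\omega|)$.
\end{lem}

\begin{proof}
The operator $W(h)$ preserves $\cD$. Conjugation by it adds $c_j(h)$ to $\phi(v_j)$, and adds $\phi(\omega h)+\br{h,\omega h}$ to $\dG(\omega)$. The latter term is cancelled by $\frac d{dt}W(h_t)=-i[\dG(\omega),W(h_t)]$, which gives \eqref{eq:weyl}. Now integrate in time, replace $h$ by $zh$, and differentiate at $z=0$ in the real and imaginary directions. This gives \eqref{eq:ann} and \eqref{eq:cre}. The computation for $H$ is identical.
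\end{proof}

Equation \eqref{eq:ann} is the usual pull-through formula. We write it, for $w\in\cK$, as
\begin{equation}\label{eq:PT}
aw_t=e^{-it(G+\omega)}aw+R_tw,\qquad R_t=-i\int_0^te^{-is(G+\omega)}JU_{t-s}P\,ds.
\end{equation}
Thus $R_tw$ is the amplitude radiated up to time $t$. The second bound in \eqref{eq:growth} below is the estimate of \cite{Ge,BFS}.

\begin{lem}\label{lem:prop}
\begin{enumerate}[(1)]
\item For $t\geq0$ we have $\|R_t(r)\|\lesssim\br{\dist(r,[0,t])}^{-3/2}$, and
\begin{equation}\label{eq:growth}
\||\omega|^{1/2}R_t\|\lesssim1,\qquad\|R_t\|^2\lesssim\br t^{2/5}.
\end{equation}
\item The space $\cK_0$ is invariant under $U_t$. If $w\in\cK_0$ and $\dist(I+s,0)\geq\ell\geq1$ for all $s\in[0,t]$, then
\begin{equation}\label{eq:transport}
\|\one_{I+t}\,aw_t\|\leq\|\one_Iaw\|+C\ell^{-1}\|w\|.
\end{equation}
\item Every normalized eigenvector $\varphi\in\cK$ of $G$ lies in $\cK_0$. Its truncation $\varphi^\ell=Q_{\R\setminus[-\ell,\ell]}\varphi$ satisfies $\|\varphi-\varphi^\ell\|\lesssim\ell^{-1}$, uniformly in $\varphi$.
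\end{enumerate}
\end{lem}

\begin{proof}
We have $\|R_t(r)\|\leq\int_0^t\|J(r-s)P\|ds$, which gives the pointwise bound. Together with \eqref{eq:PT}, it implies (2). The first bound of \eqref{eq:growth} follows from \eqref{eq:PT}, because $H_fP$ is bounded. Splitting at $|\omega|=\epsilon$ and using \eqref{eq:J}, we get $\|R_t\|\lesssim\epsilon^{-1/2}+t\epsilon^2$. Take $\epsilon=\br t^{-2/5}$.

For (3), the map $|\omega|^{-1/2}h\mapsto a(h)\varphi$ is Hilbert--Schmidt, so $a(h_{-t})\varphi\to0$ as $|t|\to\infty$. For a finite orthonormal family $(h^i)$ in $\cS((-\infty,r_0))$, \eqref{eq:PT} therefore gives
\[
\sum_i\|a(h^i)\varphi\|^2\leq\limsup_{t\to\infty}\|\one_{r<r_0}R_t\varphi\|^2\lesssim\int_{-\infty}^{r_0}\br{\dist(r,\R_+)}^{-3}dr.
\]
By density, the same bound holds for $\br{\varphi,N_{(-\infty,r_0)}\varphi}$. The limit $t\to-\infty$ treats right half lines in the same way. We conclude with $1-Q_I\leq N_I$.
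\end{proof}

The projectors $Q_I$ do not preserve $\cK$, so we shall have to restore the energy cutoff after using them. This puts few photons into a dark interval, however many there are outside.

\begin{lem}\label{lem:leak}
Let $f$ be a smooth cutoff function vanishing above $E_1$, and let $\Psi\in D(N^{1/2})$. Then $f(H)\Psi\in\cK_0$. If $\Psi$ is dark on $[\alpha,\beta]$, and $I\subset[\alpha+\ell,\beta-\ell]$ satisfies $\dist(I,0)\geq\ell\geq1$, then
\[
\|\one_I\,af(H)\Psi\|\lesssim\|f\|_{C^6}\,\ell^{-1/2}\|\Psi\|.
\]
\end{lem}

\begin{proof}
Let $b=\min(1,|\omega|^{1/2})$. For orthonormal $e_i\in\fh$ and $u_i\in\cK$, the commutation relations and the Cauchy--Schwarz inequality give
\[
\Big\|\sum_ia^*(be_i)u_i\Big\|^2\leq\sum_i\br{u_i,(1+\dG(b^2))u_i}\lesssim\sum_i\|u_i\|^2.
\]
By duality, $bPa$ is bounded on all of $\cH$. Hence $z=Pa\Psi$ satisfies $\|bz\|\lesssim\|\Psi\|$.

The adjoint of \eqref{eq:cre}, written for $H$, reads
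\[
Pae^{-isH}\Psi=e^{-is(H+|\omega|)}z-i\int_0^se^{-iu(H+\omega)}PJe^{-i(s-u)H}\Psi\,du.
\]
We used that $J$ contains only positive frequencies. Write $f(H)=\int\hat f(s)e^{-isH}ds$. Integration against $\hat f$ gives $Paf(H)\Psi=f(H+|\omega|)z+Y_1\Psi$, where by \eqref{eq:J},
\[
\|Y_1(r)\|\lesssim\br r^{-5/2}\int\br s^{7/2}|\hat f(s)|ds\lesssim\|f\|_{C^6}\br r^{-5/2}.
\]
Next fix a cutoff $g$ equal to $1$ on $[\inf\sigma(H),E_1]$ and vanishing above $E_2$. For $w=f(H)\Psi$, the same integration applied to \eqref{eq:ann} gives $aw=ag(H)w=g(H+|\omega|)aw+Y_2w$, with $\|Y_2(r)\|\lesssim\br r^{-5/2}$. Since $(1-P)g(H+|\omega|)=0$, we arrive at
\[
af(H)\Psi=f(H+|\omega|)z+Y\Psi,\qquad\|Y(r)\|\lesssim\|f\|_{C^6}\br r^{-5/2}.
\]
This proves $f(H)\Psi\in\cK_0$. The contribution of $Y$ on $I$ is $O(\|f\|_{C^6}\ell^{-2}\|\Psi\|)$.

For $\lambda\in\sigma(H)$, the second derivative of $\omega\mapsto f(\lambda+|\omega|)$ is a measure of mass $O(\|f\|_{C^2})$. So $f(H+|\omega|)$ is a convolution in $r$ whose kernel has norm $O(\|f\|_{C^2}r^{-2})$. The function $z$ vanishes on $[\alpha,\beta]$, and for $\rho\geq1$,
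\[
\|z(\cdot+\rho)-z\|=\|(e^{i\rho\omega}-1)z\|\leq2\rho^{1/2}\|bz\|.
\]
Let $n_k$ be the $L^2$ norm of $z$ on $[\beta-\ell,\beta-\ell+2^k\ell]$. Then $n_0=0$. Comparing the two halves of the next interval gives $n_{k+1}\leq\sqrt2\,n_k+2(2^k\ell)^{1/2}\|bz\|$. Hence $n_k\lesssim k(2^k\ell)^{1/2}\|\Psi\|$. The second half of the $k$-th interval is at distance at least $2^{k-1}\ell$ from $I$. By Young's inequality, the part of $z$ to the right of $\beta$ contributes at most
\[
C\|f\|_{C^2}\sum_{k\geq1}(2^k\ell)^{-1}n_k\lesssim\|f\|_{C^2}\,\ell^{-1/2}\|\Psi\|.
\]
The part to the left of $\alpha$ is symmetric.
\end{proof}

\section{Invariance and Attractivity of the Bound States}

A bounded interval $I$ induces a factorization
\[
\cH=\big(\cH_{\rm el}\otimes\cF(L^2(I;\fg))\big)\otimes\cF(L^2(I^c;\fg)).
\]
Let $\fA(I)$ be the algebra of bounded operators acting on the second factor, that is, on the photons \emph{outside} $I$. For $A\in\fA(I)$, put $A_{[t]}=e^{-it\dG(\omega)}Ae^{it\dG(\omega)}\in\fA(I+t)$. Our target consists of the vectors $A\varphi$, where $\varphi$ is a bound state and $I$ is a large neighbourhood of the origin.

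\subsection{Invariance}

The following estimate is of Cook's type. Its point is that only the norm of $A$ appears.

\begin{lem}\label{lem:inv}
Let $A\in\fA(I)$ and $t\geq0$. Assume $[-\rho,\rho]\subset I+s$ for all $s\in[0,t]$, where $\rho\geq1$. Then
\[
\|P(U_tA-A_{[t]}U_t)P\|\lesssim\rho^{-1/2}\|A\|.
\]
\end{lem}

\begin{proof}
We may take $I$ closed. The linear combinations of the $W(h)$, $h\in\cS(I^c)$, form a weakly dense $*$-subalgebra of $\fA(I)$. By Kaplansky's density theorem, it suffices to treat such a combination. Let $u,w\in\cK$ be unit vectors and $C_j=[\phi(v_j),A_{[s]}]$. Since $[\phi(v_j),W(h)]=c_j(h)W(h)$, Equation \eqref{eq:weyl} gives
\begin{equation}\label{eq:der}
\frac d{ds}\br{u_s,A_{[s]}w_s}=i\sum_{j\leq m}\big(\br{\pi_ju_s,C_jw_s}+\br{u_s,C_j\pi_jw_s}\big)+i\sum_{j>m}\br{S_ju_s,C_jw_s}.
\end{equation}
Fix a smooth function $\vartheta$, equal to $0$ for $|r|\leq1/2$ and to $1$ for $|r|\geq1$. For $y\geq1$, set
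\[
F_j^y(r)=\vartheta(r/y)\int_{-\infty}^rv_j(r')dr',\qquad v_j^y=\partial_rF_j^y.
\]
By \eqref{eq:v}, $\|F_j^y\|\lesssim\br X^qy^{-1}$ and $\|v_j^y\|\lesssim\br X^qy^{-2}$. Moreover $\||\omega|^{-1/2}v_j^y\|^2\leq\|F_j^y\|\,\|v_j^y\|$. So \eqref{eq:energy} yields
\begin{equation}\label{eq:tail}
\|\phi(v_j^y)w'\|\lesssim y^{-3/2}\|\br X^q(H_f+1)^{1/2}w'\|.
\end{equation}
Take $y=\dist(0,(I+s)^c)$. Then $v_j^y=v_j$ outside $I+s$, so $C_j=[\phi(v_j^y),A_{[s]}]$. Consequently
\[
|\br{u',C_jw'}|\leq\|A\|\big(\|\phi(v_j^y)u'\|\,\|w'\|+\|u'\|\,\|\phi(v_j^y)w'\|\big).
\]
By \eqref{eq:tail} and Lemma \ref{lem:model}, the derivative \eqref{eq:der} is $O(\|A\|y^{-3/2})$. Both ends of $I+s$ move at unit speed and stay at distance at least $\rho$ from the origin. The integral over $s$ is therefore $O(\|A\|\rho^{-1/2})$.
\end{proof}

\subsection{Attractivity}

The next proposition plays the role of the positivity of the decay rate in \cite{BPT}. If there were no uniform contraction, a limiting state would avoid the target altogether.

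\begin{prop}\label{prop:contract}
There exist $c>0$, $\theta\in(0,1)$ and $\ell_0\geq1$ with the following property. Let $\ell\geq\ell_0$, $M\geq10\ell$, and let $\xi\in\cK_0\cap{\rm Ran}\,\one(H\leq E_1)$ satisfy
\[
\|\one_{[-M,-\ell]}\,a\xi\|\leq c\|\xi\|.
\]
Then there are a normalized eigenvector $\varphi\in\cK$ of $G$ and an operator $A\in\fA([-M+8\ell,5\ell])$ such that $\|A\|\leq\|\xi\|$, $A\varphi^\ell\in D(N^{1/2})$ and
\[
\|U_{8\ell}\,\xi-A\varphi^\ell\|\leq\theta\|\xi\|.
\]
\end{prop}

\begin{proof}
Let $\|\xi\|=1$. Denote by $\delta(\xi)$ the supremum of $|\br{A\varphi,U_{8\ell}\xi}|$ over normalized eigenvectors $\varphi\in\cK$ and contractions $A\in\fA([-M+8\ell,5\ell])$, with $\sup\emptyset=0$.

It suffices to bound $\delta(\xi)$ from below by a positive constant, for $c$ small and $\ell_0$ large. Indeed, replace $\varphi$ by $\varphi^\ell$ and compose $A$ with a large cutoff on the number of photons outside the interval. By Lemma \ref{lem:prop}(3), the overlap $\tau=\br{A\varphi^\ell,U_{8\ell}\xi}$ remains bounded away from zero. Then $\|U_{8\ell}\xi-\tau A\varphi^\ell\|^2\leq1-|\tau|^2$.

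Suppose that there is no such lower bound. Then there are unit vectors $\xi_n$ as in the statement, with parameters $\ell_n\to\infty$ and $M_n\geq10\ell_n$, such that
\begin{equation}\label{eq:contra}
\|\one_{[-M_n,-\ell_n]}a\xi_n\|\to0,\qquad\delta(\xi_n)\to0.
\end{equation}
We omit the index $n$ on $\ell$ and $M$.

\medskip\noindent\emph{Step 1: a pause in the emission.} By \eqref{eq:growth} and the pigeonhole principle, there is an interval $[u,u+\sqrt\ell]\subset[0,\ell]$ such that
\[
\|\one_{[u,u+\sqrt\ell]}R_{3\ell}\xi_n\|^2\lesssim\ell^{2/5-1/2}\to0.
\]
Put
\[
s_n=3\ell-u-\tfrac12\sqrt\ell\in[2\ell,3\ell],\qquad w^n=U_{s_n}\xi_n,\qquad I_n=[-M+s_n,\tfrac18\sqrt\ell].
\]
Every bounded interval lies in $I_n$ for large $n$. Fix $T\geq0$. By \eqref{eq:PT} and \eqref{eq:contra},
\begin{equation}\label{eq:onlyR}
\|\one_{I_n+T}(aw^n_T-R_{s_n+T}\xi_n)\|\to0.
\end{equation}
For $r<0$ we have $\|R_{s_n+T}(r)\|\lesssim\br r^{-3/2}$. For $r>0$, put $u'=u+\frac12\sqrt\ell-T$, which is positive for large $n$. The identity $R_{3\ell}=e^{-iu'(G+\omega)}R_{s_n+T}+R_{u'}U_{s_n+T}$ gives
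\[
\|(R_{s_n+T}\xi_n)(r)\|\leq\|(R_{3\ell}\xi_n)(r+u')\|+C\br r^{-3/2}.
\]
If moreover $r\in I_n+T$ and $n$ is large, then $r+u'\in[u,u+\sqrt\ell]$. Hence, for every $r_0\geq1$,
\begin{equation}\label{eq:T1}
\limsup_n\|\one_{(I_n+T)\setminus[-r_0,r_0]}\,aw^n_T\|\leq C/r_0,
\end{equation}
with $C$ independent of $T$.

\medskip\noindent\emph{Step 2: compactness.} For an orthogonal projector $B\leq\one_{[-r_0,r_0]}$ on $\fh$, Equation \eqref{eq:onlyR} gives
\begin{equation}\label{eq:T2}
\limsup_n\|Baw^n_T\|\leq\int_0^\infty\|Be^{-is\omega}JP\|\,ds<\infty.
\end{equation}
Take $B=\one_{[-r_0,r_0]}-F$, where the finite rank projectors $F$ increase to $\one_{[-r_0,r_0]}$. The set $\{\br X^{-q-1}v_j(X)\,|\,X\in\R^m\}$ is precompact in $\fh$, so the integrand tends to zero for each $s$. By dominated convergence, so does the integral.

Let $\Gamma(F)$ be the projector on the vectors all of whose photons lie in ${\rm Ran}\,F$. Consider the finite rank projector
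\[
Z=\one(-\Delta+X^2\leq k)\otimes\Gamma(F)\one(N\leq k).
\]
For $I\supset[-r_0,r_0]$, let $Z^I$ be the projector defined by the same formula on the first factor of $\cH$, tensored with the identity on the second. Then
\[
1-Z^I\leq k^{-1}(-\Delta+X^2+N_I)+\dG(\one_I-F).
\]
Given $\eta>0$, choose successively $r_0$, $F$ and $k$. By \eqref{eq:T1}, \eqref{eq:T2} and Lemma \ref{lem:model}, we obtain a single $Z$ such that
\begin{equation}\label{eq:tight}
\limsup_n\|(1-Z^{I_n+T})w^n_T\|\leq\eta\qquad\text{for all }T\geq0.
\end{equation}

Take the Schmidt decomposition $w^n=\sum_i\zeta_i^n\otimes\chi_i^n$ with respect to $I_n$. The $\chi_i^n$ are orthonormal, and the $\zeta_i^n$ are orthogonal with non-increasing norms. Regard $\zeta_i^n$ as a vector of $\cH$ which is dark outside $I_n$. Thus
\[
\zeta_i^n=A_i^nw^n,\qquad A_i^n=|\Omega\rangle\langle\chi_i^n|\in\fA(I_n).
\]
By \eqref{eq:tight} at $T=0$, $\sum_i\|(1-Z)\zeta_i^n\|^2\leq\eta^2+o(1)$. By the variational principle for eigenvalues, also $\sum_{i>{\rm rank}\,Z}\|\zeta_i^n\|^2\leq\eta^2+o(1)$. Since $\eta$ is arbitrary, a subsequence of $\zeta^n=(\zeta_i^n)_i$ converges in norm to a unit vector $\zeta=(\zeta_i)_i$ of $\bigoplus_i\cH$.

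\medskip\noindent\emph{Step 3: each $P\zeta_i$ is a superposition of bound states.} By Lemma \ref{lem:inv},
\[
U_TP\zeta_i=\lim_nP(A_i^n)_{[T]}w^n_T.
\]
The contraction $(A_i^n)_{[T]}$ commutes with $Z^{I_n+T}$, and $Z^{I_n+T}=Z$ on its range. By \eqref{eq:tight}, the orbit $\{U_TP\zeta_i\}_{T\geq0}$ stays within $\eta$ of the finite dimensional space $P\,{\rm Ran}\,Z$. This holds for every $\eta$, so the orbit is precompact. Hence $P\zeta_i$ lies in the pure point subspace of $G$.

\medskip\noindent\emph{Step 4: some $P\zeta_i$ is nonzero.} Let $\mathfrak q$ be the quadratic form given by \eqref{eq:H}. We show that
\begin{equation}\label{eq:lsc}
\sum_i\mathfrak q(\zeta_i)\leq\liminf_n\mathfrak q(w^n)\leq E_1.
\end{equation}
Let $O$ be a closed operator acting only on the electrons and on the photons in a fixed bounded interval. Then $\|O\zeta^n\|=\|Ow^n\|$ and $\br{\zeta^n,O\zeta^n}=\br{w^n,Ow^n}$ for large $n$. If $OP$ is bounded, it follows that $O\zeta^n\to O\zeta$ weakly. Therefore
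\begin{equation}\label{eq:local}
\|O\zeta\|\leq\liminf_n\|Ow^n\|,\qquad\br{\zeta,O\zeta}=\lim_n\br{w^n,Ow^n}.
\end{equation}
This applies to $V+c_0|d|^2$, and to the weights and derivatives in $X$.

For any vector $w$, the quantity $\|H_f^{1/2}w\|^2\in[0,\infty]$ is the supremum of $\sum_l\|a(h^l)w\|^2$ over finite families $h^l\in\cS(\R)$ with $|\omega|^{-1/2}h^l$ orthonormal. So \eqref{eq:local} gives $\|\br X^pH_f^{1/2}\zeta\|\leq\liminf_n\|\br X^pH_f^{1/2}w^n\|$ for every $p\geq0$.

In the remaining terms, replace $v_j$ by $v_j-v_j^y$, which is supported in $[-y,y]$. By \eqref{eq:tail}, the error is $O(y^{-3/2})$, both for $\zeta$ and, uniformly in $n$, for $w^n$. Apply \eqref{eq:local} and let $y\to\infty$. This proves \eqref{eq:lsc}.

For $p$ large, $\mathfrak q$ is continuous for the norm $\|(-\Delta+H_f+1)^{1/2}\br X^p\cdot\|$. Each $\zeta_i$ has finite norm and is a limit of vectors of $\cD$ in that norm. So $\zeta_i$ lies in the form domain of $H$, and its energy is $\mathfrak q(\zeta_i)$. If all the $P\zeta_i$ vanished, the left side of \eqref{eq:lsc} would be at least $E_2>E_1$, which is impossible.

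\medskip\noindent\emph{Step 5: the overlap persists.} By Steps 3 and 4, there are an index $i$ and a normalized eigenvector $\varphi\in\cK$ with $\br{\varphi,\zeta_i}\neq0$. Apply Lemma \ref{lem:inv} to $A_i^n$ over the time $t_n=8\ell-s_n$, with $\rho=\frac18\sqrt\ell$. We get
\[
|\br{\varphi,(A_i^n)_{[t_n]}U_{8\ell}\xi_n}|\longrightarrow|\br{\varphi,\zeta_i}|>0.
\]
Since $I_n+t_n\supset[-M+8\ell,5\ell]$, the adjoint of $(A_i^n)_{[t_n]}$ is allowed in the definition of $\delta(\xi_n)$. This contradicts \eqref{eq:contra}.
\end{proof}

\section{Quantitative stability}

\subsection{Theorem \ref{thm:dark} proof}

We apply the contraction about $\ln L$ times, each time to the part of the state which has not yet relaxed. The outcome is the following proposition. It implies Theorem \ref{thm:dark}, because $1-Q_I\leq N_I$ and dark vectors can be approximated by dark vectors of $D(N^{1/2})$.

\begin{prop}\label{prop:dark}
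Let $f,L,x,t$ be as in Theorem \ref{thm:dark}, and let $\Psi\in D(N^{1/2})$ be dark on $[x-4L,x+4L]$. Then $U_tf(H)\Psi=w'+w''$, with $w',w''\in\cK_0$ and
\[
\|\one_{[x+t-2L,\,x+t+2L]}\,aw'\|+\|w''\|\lesssim L^{-1/2}(\ln L)^8\|\Psi\|.
\]
\end{prop}

\begin{proof}
We may assume $\|\Psi\|=1$ and $|f|\leq1$. For bounded $L$ take $w'=0$, so let $L$ be large. Put
\[
k_0=\lceil\ln L/|\ln\theta|\rceil,\qquad\ell=\frac L{10k_0},\qquad M_k=6L+\ell-10k\ell,\qquad E^{(k)}=E_0+\frac k{k_0}(E_1-E_0).
\]
Then $\ell\geq\ell_0$, and $M_k\geq10\ell$ for $k\leq k_0$. For $0\leq k<k_0$, choose a cutoff $0\leq f_k\leq1$ equal to $1$ on $[\inf\sigma(H),E^{(k)}]$, vanishing above $E^{(k+1)}$, with $\|f_k\|_{C^6}\lesssim k_0^6$.

We construct vectors $\xi_k\in\cK_0\cap{\rm Ran}\,\one(H\leq E^{(k)})$ such that
\begin{equation}\label{eq:ind}
\|\xi_k\|\leq\theta^k,\qquad\epsilon_k:=\|\one_{[-M_k,-\ell]}\,a\xi_k\|\leq C(k+1)k_0^6\,\ell^{-1/2}.
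\end{equation}
Let $s_0=-x-3L-\ell\geq0$ and $\xi_0=U_{s_0}f(H)\Psi$. Lemma \ref{lem:leak} on $[x-3L,x+3L]$, followed by \eqref{eq:transport}, gives \eqref{eq:ind} for $k=0$.

Given $\xi_k$, we stop if $k=k_0$ or if $\epsilon_k>c\|\xi_k\|$. Otherwise Proposition \ref{prop:contract} provides $\varphi_k$ and $A_k\in\fA(I_k)$, where $I_k=[-M_k+8\ell,5\ell]$ and $\|A_k\|\leq1$. Define
\[
\Phi_k=f_k(H)A_k\varphi_k^\ell,\qquad\xi_{k+1}=U_\ell(U_{8\ell}\xi_k-\Phi_k).
\]
Since $f_k(H)\xi_k=\xi_k$, we have
\[
\|\xi_{k+1}\|=\|f_k(H)(U_{8\ell}\xi_k-A_k\varphi_k^\ell)\|\leq\theta\|\xi_k\|.
\]
The vector $A_k\varphi_k^\ell$ is dark on $[-M_k+8\ell,-\ell]$. By Lemma \ref{lem:leak}, the norm of $a\Phi_k$ on $[-M_k+9\ell,-2\ell]$ is $O(k_0^6\ell^{-1/2})$. By \eqref{eq:transport}, the norm of $aU_{8\ell}\xi_k$ on that interval is at most $\epsilon_k+C\ell^{-1}$. Transport over the further time $\ell$ gives $\epsilon_{k+1}\leq\epsilon_k+Ck_0^6\ell^{-1/2}$. So \eqref{eq:ind} propagates.

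Let $k_1$ be the stopping index. In both stopping cases, \eqref{eq:ind} yields $\|\xi_{k_1}\|\lesssim k_0^7\ell^{-1/2}$. With $t_k=s_0+9k\ell+8\ell$, we have
\begin{equation}\label{eq:sum}
U_tf(H)\Psi=U_{t-s_0-9k_1\ell}\,\xi_{k_1}+\sum_{k<k_1}U_{t-t_k}\Phi_k.
\end{equation}

It remains to see that the $\Phi_k$ radiate little. Let $t_*=-x+\frac52L$, so that $t_k\leq t_*\leq t$. A direct computation gives
\[
I_k+t_*-t_k=\big[-\tfrac12L+k\ell,\ \tfrac{11}2L-2\ell-9k\ell\big]\supset[-0.4L,\,4.6L].
\]
Lemma \ref{lem:inv} thus applies over the time $t_*-t_k$, with $\rho=\ell$. Together with Lemma \ref{lem:prop}(3), it shows that for a suitable phase $\tau_k$,
\[
\|U_{t_*-t_k}\Phi_k-\Phi_k'\|\lesssim\ell^{-1/2},\qquad\Phi_k'=\tau_kf_k(H)(A_k)_{[t_*-t_k]}\varphi_k^\ell.
\]
The vector $(A_k)_{[t_*-t_k]}\varphi_k^\ell$ lies in $D(N^{1/2})$ and is dark on $[\ell,4.6L]$. By Lemma \ref{lem:leak}, $a\Phi_k'$ has norm $O(k_0^6\ell^{-1/2})$ on $[0.5L,4.5L]=[x-2L,x+2L]+t_*$. By \eqref{eq:transport}, the same bound holds for $aU_{t-t_*}\Phi_k'$ on $[x-2L,x+2L]+t$.

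Take $w'=\sum_{k<k_1}U_{t-t_*}\Phi_k'$ and let $w''$ be the rest of \eqref{eq:sum}. The total error is $O(k_0^7\ell^{-1/2})$, which is $O(L^{-1/2}(\ln L)^8)$.
\end{proof}

\subsection{Theorem \ref{thm:number} proof}

The theorem reduces to a bound on the radiated amplitude. We estimate it one wavelength at a time. Close to an incoming photon, we use that long wavelengths are weakly coupled. Far from all incoming photons, we use Proposition \ref{prop:dark}.

\begin{prop}\label{prop:R}
For $0\leq\nu<1$ and $\psi\in\cK_0\cap{\rm Ran}\,\one(H\leq E)$,
\[
\sup_{t\geq0}\||\omega|^{-\nu/2}R_t\psi\|\leq C_\nu\|(N+1)^{1/2}\psi\|.
\]
\end{prop}

\begin{proof}
Let $\varrho$ be the derivative of a nonzero, even, non-negative function of $C_c^\infty((-1,1))$. For $\lambda=1,2,4,\dots$, let $D_\lambda$ be the convolution with $\lambda^{-1}\varrho(r/\lambda)$. Its symbol is $\hat\varrho(\lambda\omega)$. The function $\hat\varrho$ vanishes at $0$ and nowhere else on $[-1,1]$. Hence
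\[
|\hat\varrho(\lambda\omega)|^2\lesssim\lambda|\omega|,\qquad|\omega|^{-\nu}\lesssim|\omega|+\sum_\lambda\lambda^\nu|\hat\varrho(\lambda\omega)|^2.
\]
Fix a cutoff $f$ equal to $1$ on $[\inf\sigma(H),E]$ and supported below $E_0$, and put $T=D_\lambda R_tf(H)$. In view of \eqref{eq:growth} and $\nu<1$, it suffices to prove
\begin{equation}\label{eq:goal}
\|T\psi\|\lesssim\lambda^{-1/2}(\ln2\lambda)^8\,\|(N+1)^{1/2}\psi\|.
\end{equation}

We need two bounds on $T$. As a function of $\lambda\omega$, the product $\lambda^{3/2}\hat\varrho(\lambda\omega)v_j(\omega)$ vanishes to order $5/2$ at zero. Its derivatives up to order three are integrable, uniformly in $\lambda$ and with polynomial bounds in $X$. So $\|(D_\lambda J)(r)P\|\lesssim\lambda^{-5/2}\br{r/\lambda}^{-3}$, and
\begin{equation}\label{eq:near}
\|T(r)\|\lesssim\lambda^{-3/2}\br{\dist(r,[0,t])/\lambda}^{-2}.
\end{equation}

Next consider the dyadic intervals $I$ of length $L\geq L_0:=2\lambda^2$. If $x$ is the centre of $I$, put $\hat I=[x-4L,x+4L]$, and call $I$ admissible if $[x-5L,x+5L]\subset[-t,0]$. Let $I$ be admissible and let $\Psi\in D(N^{1/2})$ be dark on $\hat I$. By \eqref{eq:PT} and Proposition \ref{prop:dark},
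\[
R_tf(H)\Psi=aw'+aw''-e^{-it(G+\omega)}af(H)\Psi.
\]
The kernel of $D_\lambda$ is supported in $[-L,L]$ and has bounded $L^1$ norm. After applying $\one_{I+t}D_\lambda$, the first term is therefore controlled by Proposition \ref{prop:dark}, and the last one by Lemma \ref{lem:leak}. For the second, $\|D_\lambda aw''\|\lesssim\lambda^{1/2}\|H_f^{1/2}w''\|\lesssim\lambda^{1/2}\|w''\|$. Thus
\begin{equation}\label{eq:far}
\|\one_{I+t}T\Psi\|\lesssim\lambda^{1/2}L^{-1/2}(\ln L)^8\|\Psi\|.
\end{equation}

We now decompose $\psi$ according to the distance to the nearest photon. Let $I'$ be the dyadic parent of $I$. Then $\hat I\subset\widehat{I'}$, and $I$ is admissible whenever $I'$ is. For admissible $I$, define
\[
\Psi_I=\begin{cases}(Q_{\hat I}-Q_{\widehat{I'}})\psi&\text{if $I'$ is admissible,}\\ Q_{\hat I}\psi&\text{otherwise.}\end{cases}
\]
This vector lies in $D(N^{1/2})$ and is dark on $\hat I$. In the first case, $\|\Psi_I\|^2\leq\br{\psi,N_{\widehat{I'}}\psi}$. For each length, the intervals $\widehat{I'}$ have bounded overlap. The second case occurs a bounded number of times for each length, since $I$ must then lie within $11L$ of $0$ or of $-t$. Hence
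\begin{equation}\label{eq:overlap}
\sum_{|I|=L}\|\Psi_I\|^2\lesssim\|(N+1)^{1/2}\psi\|^2,\qquad\sum_{|I|=L_0}\|(1-Q_{\hat I})\psi\|^2\lesssim\|N^{1/2}\psi\|^2.
\end{equation}
Here and below, sums run over admissible intervals.

Let $B$ be the complement of the union of the admissible intervals of length $L_0$. The admissible intervals containing a point of $B^c$ form a finite chain, along which the $\Psi_I$ telescope. So
\[
T\psi=\one_{B+t}T\psi+\sum_{|I|=L_0}\one_{I+t}T(1-Q_{\hat I})\psi+\sum_{L\geq L_0}\ \sum_{|I|=L}\one_{I+t}T\Psi_I.
\]
The set $B+t$ does not meet $[6L_0,t-6L_0]$. By \eqref{eq:near} and \eqref{eq:overlap}, the first two terms have norm at most
\[
C(\lambda^{-3}L_0)^{1/2}\|(N+1)^{1/2}\psi\|\lesssim\lambda^{-1/2}\|(N+1)^{1/2}\psi\|.
\]
Intervals of equal length are disjoint. By \eqref{eq:far} and \eqref{eq:overlap}, the last term has norm at most
\[
C\sum_{L\geq L_0}\lambda^{1/2}L^{-1/2}(\ln L)^8\,\|(N+1)^{1/2}\psi\|\lesssim\lambda^{-1/2}(\ln2\lambda)^8\,\|(N+1)^{1/2}\psi\|.
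\]
This proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:number}]
We have $\cU^*a\,\cU=a+i\,d\cdot g_0$. The operator $|X|\one(H_C\leq E)$ is bounded, and $\omega^{-\nu/2}g_0$ is square integrable. For $w\in{\rm Ran}\,\one(H_C\leq E)$, the norms $\|\dG(\mu)^{1/2}w\|$ and $\|\dG(\mu)^{1/2}\cU w\|$ therefore differ by at most $C\|w\|$. The same holds for $N$.So $\tilde\psi=\cU\psi$ is a physical vector of $\cK_0\cap{\rm Ran}\,\one(H\leq E)$, and $U_t\tilde\psi=\cU e^{-itH_C}\psi$. The weight $\mu$ commutes with $e^{-it(G+\omega)}$, so \eqref{eq:PT} gives
\[
\|\mu^{1/2}aU_t\tilde\psi\|\leq\|\mu^{1/2}a\tilde\psi\|+\||\omega|^{-\nu/2}R_t\tilde\psi\|.
\]
Proposition \ref{prop:R} concludes the proof.
\end{proof}

\subsection{Corollary \ref{cor:soft} proof}

Consider the span of the vectors $\cU^*f(H)\Psi$, with $f\in C_c^\infty((-\infty,\Sigma))$ and $\Psi\in D(N^{1/2})$ physical. It is dense in ${\rm Ran}\,\one(H_C<\Sigma)$. By Lemma \ref{lem:leak} and the comparison just made, each of its elements satisfies the hypotheses of Theorem \ref{thm:number} for some $E<\Sigma$. The choice $\mu=1$ gives the first claim. The choice $\nu=1/2$, $\mu=\epsilon^{-1/2}\one_{\omega\leq\epsilon}$ gives
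\[
\sup_{t\geq0}\|\dG(\one_{\omega\leq\epsilon})^{1/2}\psi_t\|\leq\|\dG(\one_{\omega\leq\epsilon})^{1/2}\psi\|+C\epsilon^{1/4}\|(N+1)^{1/2}\psi\|.
\]
The right side tends to zero with $\epsilon$, by dominated convergence.\hfill$\square$

\section{Consequences and limitations}

For the Hamiltonians considered here, Theorem \ref{thm:number} establishes the photon number hypothesis of \cite{FS2}. It does so without the small coupling and Fermi golden rule conditions assumed there. The proof needs no information on the eigenvalues of $H_C$: degenerate ground states, or excited states that survive the coupling, are simply part of the target.

After the Pauli--Fierz transformation, the model enters only through Lemma \ref{lem:model}. That lemma is immediate for a finite level system coupled linearly to the field, with form factors equal to $|k|^{1/2}$ times a smooth compactly supported function. There is then no variable $X$, and $\Sigma=\infty$. The photon bound therefore also holds for these spin--boson models at every coupling. At weak coupling, \cite{DK} gives more, namely exponential moments of $N$ and more singular form factors.

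We have not bounded exponential moments of $N$, nor reached the endpoint $\nu=1$, which is an alternative hypothesis in \cite{FS2}. The constants are not explicit, because the contraction factor $\theta$ is obtained by compactness.

\end{document}
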